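\documentclass[11pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C_\infty}}
\newcommand{\F}{\mathbb F}
\newcommand{\kb}{{\bar k}}
\newcommand{\CO}{\mathcal O}
\newcommand{\CF}{\mathcal F}
\newcommand{\CM}{\mathcal M}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
\newcommand{\CX}{\mathcal X}
\newcommand{\FA}{\mathfrak A}
\newcommand{\Fp}{\mathfrak p}
\newcommand{\Fm}{\mathfrak m}
\newcommand{\rig}{{\rm rig}}
\newcommand{\hV}{\widehat V}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spm}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Bun}{Bun}
\newcommand{\sEnd}{\mathcal E\!nd}
\renewcommand{\labelenumi}{{\rm(\alph{enumi})}}
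\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{keylemma}[thm]{Key-Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\title{Local systems that come from families of $t$-motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A uniformizable family of $t$-motives, or more generally of $\tau$-sheaves, defines a local system of $\F_q[t]$-modules on the rigid analytic space of its base. We determine which local systems arise in this way over a smooth projective base. They are those whose completion at a single prime is Galois invariant and overconvergent, and the second condition is automatic in the ordinary case. In particular, a representation over $\F_q[t]$ of the Schottky group of a Mumford curve comes from an algebraic $\tau$-sheaf if and only if one of its completions is Galois invariant. This is a function field counterpart of the relative Fontaine--Mazur conjecture for local systems with an integral structure. We also show that a smooth germ of a subvariety in the character variety of a Schottky group is Galois stable exactly when the subvariety remains algebraic in the moduli space of vector bundles.
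\end{abstract}

\section*{Introduction}

The cohomology of a smooth projective family over a complex variety $X$ is a local system of $\mathbb Z$-modules on $X(\mathbb C)$. Such local systems are rather special. The family is defined over a finitely generated field, and so the $\ell$-adic completion of its cohomology is invariant under the Galois group of that field. For irreducible local systems this is expected to be the only obstruction to a geometric origin. Over number fields Petrov \cite{Pe} has shown that the expectation follows from the relative Fontaine--Mazur conjecture of Liu and Zhu \cite{LZ}. As far as we know it is open in general, even for local systems with a $\mathbb Z$-structure.

In characteristic $p$ one replaces $\mathbb Z$ by a ring $A$ such as $\F_q[t]$, and $\mathbb C$ by $\C$. The part of motives is played by Anderson's $t$-motives \cite{An}, and more generally by $\tau$-sheaves. Only the uniformizable ones have a Betti realization. B\"ockle and Hartl \cite{BH} proved that, if all analytic fibers of a family over $X$ are uniformizable, then their Betti realizations form a local system of $A$-modules on $X^\rig$. We call the local systems obtained in this way \emph{motivic}. The modular curves of Laumon, Rapoport and Stuhler \cite{LRS} provide examples with projective base and infinite monodromy.

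A good deal is known about the passage from motives to analytic data. We mention Hartl's uniformization of moduli spaces \cite{Ha}, and Pink's Hodge conjecture, whose proof is given in \cite{HJ}. These results start from an algebraic object. The aim of this article is to go the other way, that is, to recognize the motivic local systems and to construct the algebraic family from its monodromy.

\medskip

The answer is simplest for a Mumford curve $X$ with Schottky group $\Gamma$. A representation $\psi\colon\Gamma\to\GL_r(A)$ defines a local system on $X^\rig$. For each prime $\Fp$ of $A$ it also defines a representation $\psi_\Fp$ of the \'etale fundamental group of $X$ in $\GL_r(A_\Fp)$. Theorem~\ref{ThmMumford} states:
\begin{quote}
\emph{$\psi$ is motivic if and only if, for one prime $\Fp$, the isomorphism class of $\psi_\Fp$ is fixed by the Galois group of some finitely generated field of definition of $X$.}
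\end{quote}
Nothing is assumed about the rank, semisimplicity, rigidity, ramification or Frobenius traces. In particular, Galois invariance at one prime implies it at all primes. Theorem~\ref{MainThm} treats arbitrary local systems of $A$-modules on arbitrary smooth projective varieties. There the criterion contains a second condition, \emph{overconvergence}, which takes the place of the de Rham condition of Fontaine and Mazur.

The idea of the proof is to view a local system $\Lambda$ over $\F_q[t]$ as a family of vector bundles on $X$ with parameter $t$. The moduli of this family are meromorphic functions on the whole $t$-line. Their expansions at $\Fp$ depend only on the $\Fp$-adic completion of $\Lambda$, so that Galois invariance puts the coefficients into the perfect closure of a finitely generated field. A criterion of Borel--Dwork type then shows that the moduli are algebraic functions of $t$.

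\smallskip

Section~\ref{SectDef} contains the definitions. In Section~\ref{SectKey} we prove a key lemma which bounds the expansions at all places. It shows that overconvergence is automatic for \emph{ordinary} local systems, in analogy with the main theorem of \cite{Pe}. The vector bundles we use go back to Lange and Stuhler \cite{LS} and, for Schottky groups, to Gieseker \cite{Gi} and Faltings \cite{Fa}. The relation between representations over $\F_q[[t]]$ and families of bundles fixed by Frobenius was used over finite fields by Laszlo \cite{La} and Yang \cite{Ya}.

Section~\ref{SectAlg} proves the algebraicity of the moduli. Its method is that of Dwork \cite{Dw}, Andr\'e \cite{And} and Bost \cite{Bo}. In Section~\ref{SectMain} we construct the $\tau$-sheaf and obtain the main theorem.

Section~\ref{SectMumford} specializes to Mumford curves. Besides the result stated above, it characterizes Galois stable subvarieties of the character variety of $\Gamma$ in any rank. Related problems for complex and $\ell$-adic local systems of rank one were solved by Simpson \cite{Si} and by Esnault and Kerz \cite{EK}.

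A local system does not single out a characteristic morphism $A\to\C$, and accordingly our $\tau$-sheaves may have several legs. Section~\ref{SectAMot} decides when one obtains a family of $t$-motives with the usual single leg. The last section gives two examples, one of which shows that the projectivity of $X$ cannot be dropped. We do not know whether overconvergence can be dropped in the non-ordinary case. An appendix recalls fields of moduli.

\section{Local Systems and $\tau$-Sheaves}\label{SectDef}

In this section we recall the Betti realization of a family and introduce the conditions that will characterize it.

\subsection{Definitions}

Fix a global function field $Q$ with constant field $\F_q$, and a place $\infty$ of $Q$. We write $A\subset Q$ for the ring of elements with no pole away from $\infty$, $\C$ for the completed algebraic closure of $Q_\infty$, and $\iota\colon A\to\C$ for the inclusion. Put $A_\C=A\otimes_{\F_q}\C$ and $\FA(\infty)=(\Spec A_\C)^\rig$. The points of $\FA(\infty)$ are the $\F_q$-algebra homomorphisms $y\colon A\to\C$. Choose $t\in A$ with $Q/\F_q(t)$ finite separable, and for $\rho\ge1$ in $|\C^{\!\times}|$ put
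\[
A(\rho)=A\otimes_{\F_q[t]}\C\langle t/\rho\rangle,\qquad \FA(\rho)=\Spm A(\rho).
\]
The rings $A(\rho)\subset A(1)$ are Dedekind domains and are flat over $A_\C$.

Throughout, $X$ is a smooth connected projective variety over $\C$. A vector bundle on a base change $X_D$ is \emph{defined over} a subring $D_0\subset D$ if it is isomorphic to the pullback of a vector bundle on $X_{D_0}$. For an affinoid algebra $D$ we identify coherent sheaves on $X_D$ and on $X^\rig\times\Spm D$, using relative GAGA \cite{Ko}. We denote by $\sigma$ the $q$-Frobenius of $X$, and also the endomorphism $\sigma\times{\rm id}$ of $X\times_{\F_q}\Spec A=X_{A_\C}$.

\begin{Def}
A \emph{$\tau$-sheaf} on $X$ is a vector bundle $\CF$ on $X_{A_\C}$ with a homomorphism $\tau\colon\sigma^*\CF\to\CF$. It is \emph{uniformizable} if its restriction to $X^\rig\times\FA(1)$ is analytically trivial in the sense of \cite[Def.~5.1]{BH}.
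\end{Def}

Thus our $\tau$-sheaves are algebraic and locally free. By a \emph{local system} we mean a locally constant sheaf of finitely generated projective modules on the \'etale site of $X^\rig$. By \cite[Thm.~5.10]{BH}, $\CF$ is uniformizable if and only if its $\tau$-invariants over $\FA(1)$ form a local system $\Lambda(\CF)$ of $A$-modules for which
\begin{equation}\label{EqUnif}
\Lambda(\CF)\otimes_A\CO_{X^\rig\times\FA(1)}\longrightarrow\CF|_{X^\rig\times\FA(1)}
\end{equation}
is an isomorphism.

\begin{Def}
A local system of $A$-modules is \emph{motivic} if it is isomorphic to $\Lambda(\CF)$ for a uniformizable $\tau$-sheaf $\CF$ on $X$.
\end{Def}

If $\CF$ is uniformizable, $\det\tau$ has no zero above $\FA(1)$. As $X$ is proper, its zeros lie above finitely many points of $\FA(\infty)$, the \emph{legs} of $\CF$. If there is no leg other than $\iota$, then $\CF$ is a \emph{family of $A$-motives}.

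\subsection{Associated Vector Bundles}\label{SubBundles}

It costs little to allow more general coefficients. Let $\F\subset\C$ be a finite field and $T=\Spec B$ a smooth geometrically connected affine $\F$-variety of dimension $d\ge1$. Let $c\in T(\F)$ be a point with maximal ideal $\Fm$, and let $z=(z_1,\dots,z_d)$ be regular parameters at $c$, chosen in $B$. The completion of $B$ at $c$ is $\F[[z]]$.

A nonzero prime $\Fp$ of $A$ fits into this setting as follows. We choose an $\F_q$-isomorphism $A/\Fp\cong\F$, put $B=A\otimes_{\F_q}\F$, and let $c$ be the resulting point. Then $\F[[z]]=A_\Fp$ and $T_\C=\Spec A_\C$. A local system of $A$-modules is said to have one of the properties below \emph{at $\Fp$} if its extension of scalars to $B$ has it at $c$.

Let $\Lambda$ be a local system of $B$-modules of rank $r$. By \'etale descent \cite[\S3.2]{JP} it defines a vector bundle
\[
V(\Lambda)=\Lambda\otimes_B\CO\qquad\text{on }X^\rig\times T_\C^\rig .
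\]
Its restriction to $X\times\{y\}$ is denoted $V_y$.

A \emph{field of definition} is a finitely generated subfield $k\subset\C$ containing $Q$ and $\F$, together with a model $X_k$ of $X$. Let $\kb$ be its algebraic closure in $\C$ and $G=\Aut(\kb/k)$. The finite local systems $\Lambda/\Fm^n\Lambda$ are algebraic by GAGA. Since $X$ is proper, they come from a unique lisse $\F[[z]]$-sheaf $L$ on $X_\kb$, which we call the \emph{completion} of $\Lambda$. Put $\bar L=L/\Fm L$. By Grothendieck's existence theorem there is a unique vector bundle $\hV$ on $X_{\kb[[z]]}$ with compatible isomorphisms
\[
\hV/\Fm^n\hV=(L/\Fm^nL)\otimes_\F\CO_{X_\kb}.
\]
Over $\C[[z]]$ it is the completion of $V(\Lambda)$ along $X\times\{c\}$.

\begin{Def}
We say that $\Lambda$ is, at $c$ and over $k$,
\begin{enumerate}
\item \emph{arithmetic} if $\gamma^*L\cong L$ for all $\gamma\in G$;
\item \emph{arithmetic up to parameters} if for every $\gamma\in G$ there is an $\F$-algebra automorphism $\alpha$ of $\F[[z]]$ with $\gamma^*L\cong L\otimes_{\F[[z]],\alpha}\F[[z]]$;
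\item \emph{overconvergent} if, for every absolute value on $\kb$, the bundle $\hV$ is defined over the ring of power series which converge near $z=0$;
\item \emph{ordinary} if the $\#\F$-power map of $\CO_{X_\kb}$ induces an injective endomorphism of $H^1\bigl(X_\kb,\sEnd(\bar L)\otimes_\F\CO_{X_\kb}\bigr)$.
\end{enumerate}
\end{Def}

The first three properties persist when $k$ is enlarged, and the last one is independent of $k$. If $k$ is not mentioned, we mean that the property holds for some $k$.

\section{The Key-Lemma}\label{SectKey}

The bundle $\hV$ is isomorphic to its Frobenius pullback. In this section we turn this fact into estimates. No Galois invariance is needed for them.

\begin{keylemma}\label{Key}
Let $k$ be any field of definition.
\begin{enumerate}
\item There is a subring $R\subset\kb$, integral over a finitely generated ring, such that $\hV$ is defined over the subring $\kb\cdot R[[z]]$ of $\kb[[z]]$.
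\item If $\Lambda$ is ordinary at $c$, then it is overconvergent at $c$ over $k$.
\end{enumerate}
\end{keylemma}

\begin{proof}
We work over $\kb$ and write $X$ for $X_\kb$. Let $\varphi$ be the $\#\F$-power map of $\kb$. A superscript $\varphi$ denotes base change by it. On power series it acts through the coefficients.

Choose $x_0\in X(\kb)$ with ideal sheaf $I$. Consider the algebraic stack of vector bundles $E$ of rank $r$ on $X$ together with a basis of the fiber at $x_0$. The condition $H^0(X,\sEnd(E)\otimes I)=0$ defines an open substack $P$. Its objects have no nontrivial automorphisms, so $P$ is an algebraic space locally of finite type. Its tangent space at $E$ is $H^1(X,\sEnd(E)\otimes I)$.

The bundle $E_0=\bar L\otimes_\F\CO_X$ becomes trivial on a connected finite \'etale covering, so an endomorphism of $E_0$ which vanishes at $x_0$ is zero. Hence $\hV$ and a basis of the stalk $L_{x_0}$ define a point $f\in P(\kb[[z]])$. Pullback along the relative Frobenius $X\to X^\varphi$ defines a morphism $\Phi$ from an open neighborhood of $f^\varphi(0)$ in $P^\varphi$ to $P$. By the construction of $\hV$ we have
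\begin{equation}\label{EqFixed}
\Phi(f^\varphi)=f .
\end{equation}

We write this equation in coordinates. Choose an \'etale neighborhood $(U,0)$ of $f(0)$, where $U$ is a closed subscheme of an affine space and $0$ is the origin. By Hensel's lemma $f$ lifts to $x(z)\in U(\kb[[z]])$ with $x(0)=0$. The bundle $\hV$ is the pullback along $x(z)$ of a bundle on $X\times U$. So it suffices to show that the coordinates of $x(z)$ lie in $R[[z]]$, respectively converge near $0$.

Let $N$ be an affine open neighborhood of $(0,0)$ in the fiber product $U^\varphi\times_{\Phi,P}U$, formed where $\Phi$ is defined. Embed $N$ into an affine space, with $(0,0)$ as origin, such that the projections $\pi_1\colon N\to U^\varphi$ and $\pi_2\colon N\to U$ are given by subsets of the coordinates. By \eqref{EqFixed} there is a point $y(z)=\sum_{\nu\ne0}y_\nu z^\nu$ of $N$ with
\[
\pi_1y(z)=x(z)^\varphi,\qquad \pi_2y(z)=x(z).
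\]
If $\pi_i$ is unramified at the origin, its components span the cotangent space of $N$ there. The vector $y$ of coordinates then satisfies on $N$ an identity
\begin{equation}\label{EqCoord}
y=M_i\,\pi_iy+H_i(y),
\end{equation}
where $M_i$ is a constant matrix and $H_i$ is a vector of polynomials without constant or linear terms. The coefficient of $z^\nu$ in $H_i(y(z))$ involves only the $y_{\nu'}$ with $|\nu'|<|\nu|$.

(a) The map $\pi_1$ is \'etale. So \eqref{EqCoord} holds for $i=1$, and with $M=M_1\pi_2$ it gives
\[
y_\nu-M y_\nu^\varphi=\text{coefficient of $z^\nu$ in }H_1(y(z)).
\]
The map $y\mapsto y-My^\varphi$ is an \'etale endomorphism of a vector group. It is thus an isogeny, and in particular finite. Choose a finitely generated subring $R_0\subset\kb$ over which this morphism is defined and finite, and which contains the coefficients of $H_1$. By induction on $|\nu|$, all $y_\nu$ are integral over $R_0$.

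(b) The differential of $\Phi$ at $f^\varphi(0)$ is the linearization of Frobenius on the middle term of the exact sequence
\[
0\to\bigl(\End(\bar L_{x_0})/\End(\bar L)\bigr)\otimes_\F\kb\to H^1(X,\sEnd(E_0)\otimes I)\to H^1(X,\sEnd(E_0)).
\]
Frobenius is bijective on the left term, and injective on the right one by hypothesis. So $\Phi$ is unramified at $f^\varphi(0)$, and \eqref{EqCoord} holds for $i=2$.

Fix an absolute value on $\kb$, and let $C\ge1$ bound the coefficients of $M_2$ and $H_2$. We claim that $|y_\nu|\le C^{4|\nu|-2}$. Assume this for smaller $|\nu|$. Each monomial of $H_2$ has at least two factors, so the coefficient of $z^\nu$ in $H_2(y(z))$ has absolute value at most $C^{4|\nu|-3}$. From $(\pi_2y_\nu)^\varphi=\pi_1y_\nu$ we get $|\pi_2y_\nu|\le|y_\nu|^{1/\#\F}$. Therefore
\[
|y_\nu|\le\max\bigl\{C\,|y_\nu|^{1/\#\F},\;C^{4|\nu|-3}\bigr\}.
\]
This gives $|y_\nu|\le\max\{C^2,C^{4|\nu|-3}\}$ and proves the claim.
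\end{proof}

\section{Algebraicity of the Moduli}\label{SectAlg}

We now use that $\hV$ extends analytically to all of $T^\rig$. The goal is Theorem~\ref{ThmAlg} on the field of moduli $k(\hV)\subset\Frac\kb[[z]]$ of $\hV$; see the appendix for this notion.

\subsection{A Criterion of Borel--Dwork Type}

Embed $T$ as a closed subvariety of degree $\delta$ in an affine $\F$-space with coordinates $v=(v_1,\dots,v_l)$, such that $c$ is the origin. Let $C'\supset\kb$ be a complete algebraically closed valued field. For $\rho\ge1$ in $|C'^\times|$, let $\CO_\rho\subset C'[[z]]$ be the image of the Tate algebra $C'\langle v/\rho\rangle$, whose Gauss norm we write as $\|\cdot\|_\rho$.

A nonzero element $h\in\Frac C'[[z]]$ has an order $\ord h\in\mathbb Z$ at the origin, and an initial form $\ini h\in C'(z)$ which is homogeneous of degree $\ord h$. Absolute values are always extended to polynomials and rational functions by the Gauss norm of radius one.

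\begin{lemma}\label{Schwarz}
If $H\in C'\langle v/\rho\rangle$ has image $h\ne0$ of order $\mu$, then $|\ini h|\le\|H\|_\rho\,\rho^{-\mu/\delta}$.
\end{lemma}

\begin{proof}
Let $B'\subset B$ be the $\F$-span of the monomials in $v$ of degree less than $\mu/\delta$. By B\'ezout's theorem $B'\cap\Fm^\mu=0$. So for each $\nu$ with $|\nu|=\mu$ there is an $\F$-linear form $\lambda$ on $B/\Fm^{\mu+1}$ which kills $B'$ and which on $\Fm^\mu/\Fm^{\mu+1}$ is the coefficient of $z^\nu$. If $H=\sum H_Jv^J$, the coefficient of $z^\nu$ in $h$ equals $\sum_{|J|\ge\mu/\delta}H_J\lambda(v^J)$. As $\lambda(v^J)\in\F$, the estimate follows.
\end{proof}

An absolute value on $k$ is \emph{divisorial} if it belongs to a prime divisor on a normal projective model of $k$ over $\F$. By a theorem of Zariski, this holds if it is discrete and its residue field has transcendence degree ${\rm trdeg}(k/\F)-1$.

\begin{prop}\label{BorelDwork}
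Assume that $C'$ induces a divisorial absolute value on $k$. Let $g_0,\dots,g_d\in\Frac\kb[[z]]$ have the following properties.
\begin{enumerate}
\item They lie in $\Frac(\kb\cdot R[[z]])$, with $R$ as in Key-Lemma~\ref{Key}.
\item For every absolute value on $\kb$ they are quotients of convergent series.
\item They lie in $\Frac\CO_\rho$ for every $\rho$.
\item For every $\gamma\in G$, acting on coefficients, there is an $\F$-automorphism $\alpha$ of $\F[[z]]$, acting by substitution, with $\gamma g_i=\alpha g_i$ for all $i$.
\end{enumerate}
Then $g_0,\dots,g_d$ are algebraically dependent over $\kb$.
\end{prop}

\begin{proof}
Choose a normal projective model of $k$ on which the given absolute value belongs to a prime divisor $w_0$. The absolute values $|a|_w=\exp(-\deg(w)\ord_w a)$, for all prime divisors $w$, satisfy the product formula. Extend each of them to $\kb$. For $w_0$ we use the absolute value of $C'$, suitably rescaled.

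Suppose that the $g_i$ are algebraically independent. The space of polynomials over $\kb$ of degree at most $N$ in $d+1$ variables has dimension $n=\binom{N+d+1}{d+1}$. We filter it by $o(P)=\ord P(g_0,\dots,g_d)$. A basis $P_1,\dots,P_n$ is \emph{adapted} if each step of the filtration is spanned by some of the $P_i$. The mean $\bar o=\frac1n\sum o(P_i)$ is the same for all adapted bases.

Write $g_i=e_i/e$ with $e,e_i\in\kb\cdot R[[z]]$. Since $e^NP(g)$ is a power series and $\dim\kb[[z]]/(z)^m\le m^d$, at most $m^d$ of the $P_i$ satisfy $o(P_i)+N\ord e<m$. Taking $m=\lfloor(n/2)^{1/d}\rfloor$ we find $\bar o\ge m/2-N\ord e$. Hence
\begin{equation}\label{EqMean}
\bar o/N\longrightarrow\infty\qquad\text{for }N\to\infty .
\end{equation}

For an adapted basis the rational functions $\ini P_i(g)$ are linearly independent. With $n$ independent $d$-tuples of variables $u_1,\dots,u_n$ we therefore obtain a nonzero rational function
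\[
\Delta=\frac{\det\bigl((\ini P_i(g))(u_j)\bigr)_{i,j}}{\det(P_1,\dots,P_n)}\in\kb(u_1,\dots,u_n),
\]
where the denominator is taken with respect to the monomial basis. Two adapted bases differ by a block triangular matrix, and their initial forms differ by its diagonal blocks. So $\Delta$ does not depend on the adapted basis. We estimate $\sum_w\log|\Delta|_w$ from both sides.

\smallskip
\emph{Lower bound.} Let $\gamma$ and $\alpha$ be as in (d), and let $\alpha_0\in\GL_d(\F)$ be the linear part of $\alpha$. From $\gamma(P(g))=\alpha((\gamma P)(g))$ we see that $\gamma$ permutes the adapted bases, and that $\gamma\Delta$ arises from $\Delta$ by applying $\alpha_0$ to each $u_j$. This substitution preserves Gauss norms, so $|\gamma\Delta|_w=|\Delta|_w$.

For a nonzero rational function $\Xi$ over $\kb$ put ${\rm ht}(\Xi)=\sum_w\int_G\log|\gamma\Xi|_w\,d\gamma$, with Haar measure of mass one. This is additive on products. It vanishes on constants by the product formula, and so it is nonnegative on polynomials. As $\Delta\prod_j(\ini e)(u_j)^N$ is a polynomial,
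\begin{equation}\label{EqLower}
\sum_w\log|\Delta|_w={\rm ht}(\Delta)\ge-nN\,{\rm ht}(\ini e).
\end{equation}

\smallskip
\emph{Upper bound.} We claim that there are real numbers $a_w,b_w$, independent of $N$ and $P\neq0$, with
\begin{equation}\label{EqLocal}
\log|\ini P(g)|_w\le\log|P|_w+a_w\,o(P)+b_wN .
\end{equation}
For almost all $w$ the coefficients of $e$ and the $e_i$ are $w$-integral and $|\ini e|_w=1$. There we take $a_w=b_w=0$. For any other $w\ne w_0$ use (b) to write $g_i=h_i/h$, where the coefficients of degree $\mu$ of $h$ and the $h_i$ are at most $\exp(b+a\mu)$. Those of $h^NP(g)$ are then at most $|P|_w\exp(Nb+a\mu)$. With $\mu=o(P)+N\ord h$ this gives \eqref{EqLocal} for $a_w=a$.

Now fix $\rho$ with $\delta^{-1}\log\rho>\sum_{w\ne w_0}a_w$, and use (c) to write $g_i=h_i/h$ with $h,h_i\in\CO_\rho$. The series $h^NP(g)$ has order at least $o(P)$. It has a preimage in the Tate algebra of norm at most $|P|_{w_0}\exp(Nb)$, for a constant $b$. So Lemma~\ref{Schwarz} gives \eqref{EqLocal} at $w_0$ with $a_{w_0}=-\delta^{-1}\log\rho$. Thus $\sum_wa_w<0$.

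For each $w$ there is an adapted basis whose matrix is invertible over the valuation ring of $w$. Computing $\Delta$ with it yields $\log|\Delta|_w\le n(a_w\bar o+b_wN)$. Together with \eqref{EqLower} we get
\[
-N\,{\rm ht}(\ini e)\le\bar o\sum_wa_w+N\sum_wb_w ,
\]
which contradicts \eqref{EqMean}.
\end{proof}

\subsection{Change of Place}

If $k$ is not a global field, the absolute value induced by $\C$ need not be divisorial. We repair this by moving $X$ a little.

\begin{lemma}\label{Move}
There are a complete algebraically closed field $C'$, an $\F$-embedding $j\colon\kb\to C'$ which induces a divisorial absolute value on $k$, and a local system of $B$-modules on $X_{C'}^\rig$ whose completion is $j^*L$.
\end{lemma}

\begin{proof}
Let $k_0$ be the algebraic closure of $Q$ in $\C$. It is dense in $\C$. Choose an affine $k_0$-variety $S$ with function field $kk_0$, an \'etale map $\xi\colon S\to\mathbb A^e$, and a smooth projective family $\CX\to S$ with generic fiber $X_{kk_0}$. The inclusion $kk_0\subset\C$ is a point $s\in S(\C)$ with fiber $X$. The map $\xi$ identifies small neighborhoods $W$ of $s$ in $S_\C^\rig$ with closed polydiscs.

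For small $W$ the local system $\Lambda$ extends to a local system $\Lambda_W$ on $\CX_W$. To see this, describe $\Lambda$ by a locally constant \v Cech cocycle on finitely many \'etale affinoids covering $X^\rig$. We may assume that each of them is given, over the fiber of an affinoid of $\CX_W$, by $m$ equations in $m$ variables with invertible Jacobian \cite[\S3.1]{JP}. Lift these equations. In a quasi-compact space over $W$, a quasi-compact open subset which contains the fiber at $s$ contains the preimage of a smaller polydisc. So after shrinking $W$ the lifts are \'etale and cover $\CX_W$, the idempotents on their double and triple fiber products lift, and the cocycle extends.

Let $C'$ be the completed algebraic closure of $\Frac\CO(W)$ for the Gauss norm, and let $\Lambda'$ be the pullback of $\Lambda_W$ to the fiber over $C'$. The map $\CO(S)\to\CO(W)$ gives an embedding $j_0\colon kk_0\to C'$. A center and the radii of $W$ are defined over a global field $k_1\subset k_0$. On $k_1(\xi)$ the Gauss norm is discrete, with residue field of transcendence degree $e$. As $k\,k_1(\xi)$ is finite over both $k$ and $k_1(\xi)$, the absolute value induced on $k$ is divisorial.

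It remains to compare the completions. The sheaf $L/\Fm^nL$ spreads out to $\CX\times_SS_n$ for an integral \'etale $S$-scheme $S_n$ whose function field lies in $\kb$. Let $s_n\in S_n(\C)$ be the resulting point above $s$, and let $Y$ be the connected component of $\Spec\CO(W)\times_SS_n$ through $(s,s_n)$. By GAGA, $\Lambda_W/\Fm^n\Lambda_W$ gives a second finite local system on $\CX_Y$. The two are isomorphic on the fiber at $(s,s_n)$. Their sheaf of isomorphisms is finite \'etale over $\CX_Y$, and its direct image on $Y$ is locally constant by smooth and proper base change. So they are isomorphic on all geometric fibers.

As $Y$ is \'etale over the domain $\CO(W)$, the generic point $\Spec C'\to\Spec\CO(W)$ lifts to $Y$. Hence some extension $j\colon\kb\to C'$ of $j_0$ satisfies $\Lambda'/\Fm^n\Lambda'\cong j^*(L/\Fm^nL)$. These $j$ form a closed subset of the profinite set of all extensions, and the subsets decrease with $n$. So one $j$ works for all $n$. The sets of isomorphisms are finite, so the isomorphisms can be chosen compatibly.
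\end{proof}

\begin{thm}\label{ThmAlg}
Let $\Lambda$ be overconvergent at $c$ over $k$.
\begin{enumerate}
\item If $\Lambda$ is arithmetic up to parameters over $k$, then $k(\hV)$ has transcendence degree at most $d$ over $k$.
\item If $\Lambda$ is arithmetic over $k$, every element of $k(\hV)$ is algebraic over $k(z)$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $C'$ from Lemma~\ref{Move}. The local system given there shows, by GAGA over the affinoid $\{|v|\le\rho\}$ of $T_{C'}^\rig$, that the pullback of $\hV$ to $C'[[z]]$ is defined over $\CO_\rho$ for every $\rho$. Together with Key-Lemma~\ref{Key}(a), overconvergence and Proposition~\ref{Moduli}(a), this shows that the elements of $k(\hV)$ satisfy (a), (b) and (c) of Proposition~\ref{BorelDwork}.

Under the hypothesis of (a), for each $\gamma$ the base changes of $\hV$ along $\gamma$ and along some $\alpha$ are isomorphic. By Proposition~\ref{Moduli}(b), $\gamma$ and $\alpha$ agree on $k(\hV)$. So any $d+1$ elements of this field are algebraically dependent. Under the hypothesis of (b) we may take $\alpha={\rm id}$, and we apply Proposition~\ref{BorelDwork} to $g,z_1,\dots,z_d$ for $g\in k(\hV)$.
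\end{proof}

\section{Motivic Local Systems}\label{SectMain}

We return to coefficients in $A$ and prove the main result.

\begin{thm}\label{MainThm}
Let $X$ be a smooth connected projective variety over $\C$ and $\Lambda$ a local system of $A$-modules on $X^\rig$. The following are equivalent:
\begin{enumerate}
\item $\Lambda$ is motivic;
\item all completions of $\Lambda$ descend to one model of $X$ over a finitely generated field, and $\Lambda$ is overconvergent at every prime;
\item $\Lambda$ is arithmetic and overconvergent at some prime;
\item the vector bundle $V(\Lambda)$ on $X_{A(1)}$ is defined over $A_\C$.
\end{enumerate}
If $\Lambda$ is ordinary at $\Fp$, then it is motivic if and only if it is arithmetic at $\Fp$.
\end{thm}

We need a lemma on the fields $\CQ=\Frac A_\C$ and $\CM_\rho=\Frac A(\rho)$.

\begin{lemma}\label{Disjoint}
If $\CQ'/\CQ$ is a finite field extension, then $\CQ'\otimes_\CQ\CM_\rho$ is a field for all large $\rho$.
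\end{lemma}

\begin{proof}
Since $[\CQ:\CQ^p]=p$, the extension is simple. Suppose that the minimal polynomial of a generator is reducible over every $\CM_\rho$. Then one of its finitely many nontrivial monic factors over $\CM_1$ has coefficients in all $\CM_\rho$. So it suffices to show that an element $g\in\bigcap_\rho\CM_\rho$ which is algebraic over $\CQ$ lies in $\CQ$.

We may assume that $g$ is integral over $A_\C$, and then $g\in A(\rho)$ for all $\rho$. For $a\in A$, the trace of $ag$ from $A(\rho)$ to $\C\langle t/\rho\rangle$ is an entire function which is integral over $\C[t]$. It has polynomial growth and is therefore a polynomial. As the trace form of $Q/\F_q(t)$ is nondegenerate, $g\in\CQ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
(a)$\Rightarrow$(b). Let $\Lambda=\Lambda(\CF)$, and choose a finitely generated field $k$ over which $X$, $\CF$ and $\tau$ are defined. By \eqref{EqUnif}, $\tau$ is bijective modulo $\Fp^n$. The $\tau$-invariants of $\CF/\Fp^n\CF$ thus form a finite local system on $X_k$, and by \eqref{EqUnif} it induces $\Lambda/\Fp^n\Lambda$. It follows also that $\hV$ is the pullback of $\CF$ along $A\otimes_{\F_q}\kb\to\kb[[z]]$. The series in the image of this map have bounded coefficients for every absolute value.

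The implication (b)$\Rightarrow$(c) is clear.

\smallskip
(c)$\Rightarrow$(d). We first descend $V=V(\Lambda)$ generically. Expansion at $c$ embeds all $\CM_\rho$ into $\C((z))$, and over this field $V$ becomes $\hV$. Let $\Omega$ be an algebraic closure of $\C((z))$. By Theorem~\ref{ThmAlg}(b) and Proposition~\ref{Moduli}(c) there are an extension $\CQ'\subset\Omega$ of $\CQ$, of finite degree $n$, and a bundle $E'$ on $X_{\CQ'}$ with $E'_\Omega\cong V_\Omega$.

Write the direct image of $E'$ on $X_\CQ$ as $\bigoplus E_i^{n_i}$, with pairwise non-isomorphic indecomposable $E_i$. The quotient $\CQ_i$ of $\End(E_i)$ by its radical is a finite-dimensional division algebra over $\CQ$. By Tsen's theorem it is a field. Let $\rho$ be so large that Lemma~\ref{Disjoint} applies to $\CQ'$ and all $\CQ_i$. Then $\End(E_i)\otimes\CM_\rho$ is local, so the $E_i$ remain indecomposable over $\CM_\rho$. They also remain pairwise non-isomorphic. Moreover $\CQ'\otimes\CM_\rho$ is a subfield of $\Omega$, over which $E'$ and $V$ are isomorphic. Taking direct images gives
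\[
V^n\cong\bigoplus E_i^{n_i}\qquad\text{on }X_{\CM_\rho}.
\]
By the Krull--Schmidt theorem $n$ divides every $n_i$. The bundle $E=\bigoplus E_i^{n_i/n}$ on $X_\CQ$ is thus isomorphic to $V$ over $\CM_\rho$ for all large $\rho$.

Extend $E$ to a vector bundle over $A_\C[1/a]$, for a nonzero $a\in\C[t]$. Choose $\rho$ large, and such that all roots of $a$ have absolute value at most $\rho$. After multiplying $a$ by another polynomial with roots in this disc, $E$ and $V$ are isomorphic over $A(\rho)[1/a]$. The map $A_\C\to A(\rho)$ is flat and is bijective modulo $a$. By formal gluing \cite[Tag 05ES]{St}, applied on affine open subsets of $X$, the bundles $E$ and $V$ come from one sheaf on $X_{A_\C}$. It is a vector bundle because $A_\C[1/a]\times A(\rho)$ is faithfully flat over $A_\C$.

\smallskip
(d)$\Rightarrow$(a). Let $\CF$ be a vector bundle on $X_{A_\C}$, and identify it with $V$ over $A(1)$. On $V$ we have the canonical isomorphism $\tau_V\colon\sigma^*V\to V$, whose sheaf of invariants is $\Lambda$. By flat base change $\tau_V$ lies in the finite $A(1)$-module $\Hom(\sigma^*\CF,\CF)\otimes_{A_\C}A(1)$. As $A_\C$ is dense in $A(1)$, there are algebraic homomorphisms $\tau\colon\sigma^*\CF\to\CF$ for which $u=\tau\tau_V^{-1}$ is arbitrarily close to $1$ in the finite $A(1)$-algebra $\End(V)$.

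On this Banach algebra $\kappa(e)=\tau_V\,\sigma^*(e)\,\tau_V^{-1}$ is a $\sigma$-linear ring endomorphism. Writing $e$ in terms of finitely many module generators shows that $\|\kappa(e)\|\le C\|e\|^q$ for a constant $C$. So if $u$ is close enough to $1$, the product $g=u\,\kappa(u)\,\kappa^2(u)\cdots$ converges to an automorphism of $V$. It satisfies $g=u\,\kappa(g)$, that is, $g\,\tau_V=\tau\,\sigma^*(g)$. Hence $(\CF,\tau)\cong(V,\tau_V)$ over $\FA(1)$. Thus $(\CF,\tau)$ is uniformizable and $\Lambda(\CF)\cong\Lambda$.

The last assertion now follows from Key-Lemma~\ref{Key}(b).
\end{proof}

\section{Mumford Curves}\label{SectMumford}

In this section and the next, $X$ is a Mumford curve of genus at least one, with Schottky group $\Gamma$. A representation $\psi\colon\Gamma\to\GL_r(B)$ defines a local system $\Lambda_\psi$ on $X^\rig$, and we transfer our terminology from $\Lambda_\psi$ to $\psi$. Here no hypothesis beyond Galois invariance remains, for the following reason.

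\begin{lemma}\label{Ordinary}
Every $\psi$ is ordinary at every point $c$.
\end{lemma}

\begin{proof}
Let $\Gamma'$ be the kernel of $\psi$ modulo $\Fm$, and $Y\to X$ the corresponding Galois covering. Then $Y$ is a Mumford curve whose genus is the rank of $\Gamma'$. From $\Hom(\Gamma',\F)\subset H^1_{\text{\'et}}(Y,\F)$ we see that $H^1(Y,\CO_Y)$ has a basis fixed by Frobenius. For $N=\sEnd(\bar L)$, viewed also as a $\Gamma/\Gamma'$-module, the Hochschild--Serre spectral sequence gives an exact sequence
\[
0\to H^1(\Gamma/\Gamma',N)\otimes_\F\C\to H^1(X,N\otimes_\F\CO_X)\to N\otimes_\F H^1(Y,\CO_Y).
\]
Frobenius is injective on the outer terms, hence on the middle one.
\end{proof}

With Theorem~\ref{MainThm} we obtain:

\begin{thm}\label{ThmMumford}
For a representation $\psi\colon\Gamma\to\GL_r(A)$ the following are equivalent:
\begin{enumerate}
\item $\psi$ is motivic;
\item $\psi$ is arithmetic at one prime of $A$;
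\item all completions of $\psi$ extend to the \'etale fundamental group of one model of $X$ over a finitely generated field.\qed
\end{enumerate}
\end{thm}

We next consider families of representations which are preserved by the Galois group, but not necessarily fixed. Let $X$ have genus at least two, and let $M_X$ be the moduli space of semistable bundles of rank $r$ and degree zero. Suppose that $\psi\colon\Gamma\to\GL_r(B)$ is absolutely irreducible modulo $\Fm$. Then $V_c$ is stable. Indeed, it is trivial on the covering $Y$, and a subbundle of degree zero of a trivial bundle is constant.

Let $\CR$ be the universal deformation ring of $\bar L$ for complete local $\F$-algebras. For $k$ large, $G$ fixes the class of $\bar L$ and acts on $\CR$. We assume that the map $\CR\to\F[[z]]$ defined by $L$ is surjective. This holds, for instance, if $T$ is \'etale over a subvariety of the character variety of $\Gamma$.

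\begin{thm}\label{ThmStable}
In this situation the following are equivalent:
\begin{enumerate} 
\item for some field of definition, $\Spf\F[[z]]\subset\Spf\CR$ is stable under $G$;
\item the semistable bundles among the $V_y$, $y\in T(\C)$, lie on an algebraic subvariety of $M_X$ of dimension at most $\dim T$.
\end{enumerate}
\end{thm}

\begin{proof}
(a)$\Rightarrow$(b). The group $G$ acts on the quotient $\F[[z]]$ of $\CR$, so $\psi$ is arithmetic up to parameters. It is overconvergent by Lemma~\ref{Ordinary} and Key-Lemma~\ref{Key}. By Theorem~\ref{ThmAlg}(a) and Proposition~\ref{Moduli}(d), the morphism $\Spec\kb[[z]]\to M_X$ defined by $\hV$ factors through a closed subvariety $Z$ of dimension at most $d$. The locus where $V_y$ is semistable is the complement of a proper analytic subset in the smooth connected space $T_\C^\rig$, and so is smooth and connected. The preimage of $Z$ in it is an analytic subset containing the formal neighborhood of $c$. Hence it is the whole locus.

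(b)$\Rightarrow$(a). Enlarge $k$ so that the subvariety $Z$ in (b) and the point $V_c$ are defined over it. As $V_c$ is stable, the completion of $M_X$ at $V_c$ is its universal deformation space. The universal deformation of $\bar L$ thus defines a $G$-equivariant morphism from $\Spf(\CR\,\widehat\otimes_\F\,\kb)$ to this completion. Its tangent map
\[
H^1_{\text{\'et}}(X_\kb,\sEnd(\bar L))\otimes_\F\kb\longrightarrow H^1(X_\kb,\sEnd(V_c))
\]
is injective by Artin--Schreier theory, so the morphism is a closed immersion. It identifies $\Spf\kb[[z]]$ with an integral closed formal subscheme of dimension $d$ in the completion of $Z$, hence with one of the finitely many irreducible components of that completion. An open subgroup of $G$ preserves each component.
\end{proof}

\section{Families of $A$-Motives}\label{SectAMot}

Theorem~\ref{ThmMumford} does not say where the legs are. We now read them off from the bundles $V_y$. For a point $y\colon A\to\C$ of $\FA(\infty)$, let $y^q$ be its composite with the $q$-power map. Then $\sigma^*V_y\cong V_{y^q}$. We call $\{y^{q^n}:n\in\mathbb Z\}$ the \emph{orbit} of $y$.

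\begin{lemma}\label{Compare}
For a uniformizable $\tau$-sheaf $\CF$, the map \eqref{EqUnif} extends to a homomorphism $h\colon V(\Lambda(\CF))\to\CF$ on $X^\rig\times\FA(\infty)$ which commutes with $\tau$. It is bijective above $y$ unless $y=s^{q^n}$ for a leg $s$ and some $n\ge0$.
\end{lemma}

\begin{proof}
The $\tau$-invariants over $\FA(1)$ extend to $\FA(\infty)$ by \cite[Prop.~3.4]{BH}. This gives $h$. As $X$ is proper, $\det h$ vanishes above only finitely many points of each $\FA(\rho)$, and above none of $\FA(1)$. So $h$ is bijective above $y^{q^{-n}}$ for large $n$. By the relation $h\,\tau_V=\tau\,\sigma^*(h)$, bijectivity passes from a point $y'$ to $y'^q$ unless $y'^q$ is a leg.
\end{proof}

A local system cannot distinguish $X$ from its purely inseparable coverings. They must therefore be allowed in the following statement.

\begin{thm}\label{ThmAMot}
For a representation $\psi\colon\Gamma\to\GL_r(A)$ which is absolutely irreducible over $Q$, the following are equivalent:
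\begin{enumerate}
\item for some $n\ge0$, the pullback of $\Lambda_\psi$ along the relative Frobenius $X^{(q^{-n})}\to X$ is the Betti realization of a uniformizable family of $A$-motives;
\item $\psi$ is arithmetic at one prime, and $V_y$ is semistable for all $y$ outside the orbit of $\iota$.
\end{enumerate}
\end{thm}

\begin{proof}
Base change by the $q^n$-power map of $\C$ shows that (a) holds if and only if $\Lambda_\psi\cong\Lambda(\CF)$ for a uniformizable $\tau$-sheaf $\CF$ on $X$ with no leg other than $\iota^{q^n}$.

(a)$\Rightarrow$(b). The first assertion is part of Theorem~\ref{ThmMumford}. If $y$ is not in the orbit of $\iota$, Lemma~\ref{Compare} gives $(\sigma^m)^*V_y\cong\CF_{y^{q^m}}$ for all $m\ge0$. The degrees of subbundles are bounded in the algebraic family $\CF$. So the bundle $V_y$, which has degree zero, has no subbundle of positive degree.

(b)$\Rightarrow$(a). By Theorem~\ref{ThmMumford} we have $\Lambda_\psi=\Lambda(\CF)$ for some $\CF$. By Burnside's theorem $\psi$ is absolutely irreducible modulo almost all primes. So one fiber $\CF_y$ is stable, and then all but finitely many are.

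In each orbit which contains a leg, choose a point $s$ such that $\CF_s$ is stable and no $s^{q^m}$ with $m\ge1$ is a leg. In the orbit of $\iota$ take $s=\iota^{q^n}$ with $n\ge0$. There are only finitely many points $s^{q^m}$ with $m<0$ above which $h$ is not bijective. Replace $\CF$ by the subsheaf which equals $h(V)$ near these fibers and equals $\CF$ elsewhere. It is locally free, and it is algebraic by GAGA on the thickened fibers. Nothing has changed over $\FA(1)$. The relation $h\,\tau_V=\tau\,\sigma^*(h)$ shows that we again have a $\tau$-sheaf, that only the points $s$ can be legs, and that above $s$ the map $\tau$ is $h$ composed with an isomorphism.

Let $s$ be one of these points, not in the orbit of $\iota$, and let $\varpi$ be a local parameter at $s$. Let $\varpi^e$ be the largest power dividing $h$ along $X\times\{s\}$. Then $\varpi^{-e}h$ induces a nonzero map from the semistable bundle $V_s$ to the stable bundle $\CF_s$ of the same rank and degree. Such a map is bijective. Thus above $s$ the map $\tau$ is $\varpi^e$ times an isomorphism.

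Since $s\notin\FA(1)$, the subring $s(A)\subset\C$ is a lattice. The motive of the associated Drinfeld module is a uniformizable $\tau$-sheaf $\mathcal N$ of rank one over $\C$, with a single simple leg at $s$ \cite{An}. After tensoring with an invertible $A$-module we have $\Lambda(\mathcal N)\cong A$. Replacing $\CF$ by $\CF\otimes\mathcal N^{\otimes-e}$ removes the leg $s$ and preserves $\Lambda(\CF)$. We do this for every such $s$.
\end{proof}

\section{Two Examples}

Let $A=\F_q[t]$ and $\theta=\iota(t)$. The first example is a representation which is not motivic.

\begin{example}
Let $X=\mathbb G_m/\pi^{\mathbb Z}$ be a Tate curve, and let $\psi$ send the generator of $\Gamma$ to $\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$. For $y_n=\pi^n+\pi^{-n}$ with $n\ge1$ the eigenvalues are $\pi^{\pm n}$, so $V_{y_n}$ is trivial. The points $y_n$ lie in infinitely many orbits. On the other hand $H^0(X,V_y)=0$ for $|y|\le1$ and $y\ne2$. If $\psi$ came from a $\tau$-sheaf $\CF$, then by Lemma~\ref{Compare} the Zariski closed set $\{y:H^0(X,\CF_y)\ne0\}$ would be infinite without being the whole line. So $\psi$ is not motivic, and by Theorem~\ref{ThmMumford} it is arithmetic at no prime.
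\end{example}

The second example shows that on an affine curve descent at one prime does not imply descent at another.

\begin{example}
Partition the positive integers into infinite sets $J_0,J_1,\dots$. Each of them has uncountably many subsets. So we can successively choose $I_j\subset J_j$ such that the numbers $\beta_j=\sum_{i\in I_j}\theta^{-i}$ are algebraically independent over $Q$. Put
\[
f=\sum_{j\ge0}\;\sum_{i\in I_j}\theta^{-i}\,t^{q^i}(t-1)^j\;\in\;\C\langle t\rangle .
\]
The Taylor coefficients of $f$ at $t=0$ lie in $Q$. Since $t^{q^i}=1+(t-1)^{q^i}$, its $j$-th Taylor coefficient $f_j$ at $t=1$ lies in $\beta_j+Q$.

On the affine line with coordinate $x$, the matrix $\left(\begin{smallmatrix}1&fx\\0&1\end{smallmatrix}\right)$ defines a rigid analytic $\tau$-sheaf over $A(1)$. It is analytically trivial by \cite[Prop.~5.3]{BH}, so its invariants form a local system $\Lambda$. The $t$-adic completion of $\Lambda$ descends to $\mathbb A^1_Q$, and the associated vector bundle is trivial.

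The $(t-1)$-adic completion descends to no finitely generated field $k$. Indeed, the covering which trivializes $\Lambda/(t-1)^n\Lambda$ splits only finitely many $\F_q$-torsors. Among them are the torsors $u-u^q=f_jx$ for $j<n$, and such a torsor determines $f_j$. Descent to $k$ would thus force all $f_j$ to be algebraic over $k$. In particular $\Lambda$ does not come from an algebraic $\tau$-sheaf.
\end{example}

\begin{question}
Is an arithmetic local system on a projective variety always overconvergent, at least if it is absolutely irreducible? One may also ask whether every geometrically irreducible lisse $\F_q((z))$-sheaf on $X_k$ is, up to a twist, a specialization of an algebraic $\tau$-sheaf with finitely generated coefficient ring. Our method does not reach this, because it is the $A$-structure which provides the analytic continuation in $z$.
\end{question}

\appendix
\section{Review of Fields of Moduli}

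Let $X_k$ be a projective variety over a field $k$. The stack $\Bun$ of vector bundles on $X_k$ is algebraic and locally of finite type, with affine diagonal of finite type \cite[Thm.~4.6.2.1]{LM}. Each of its points $\xi$ has a residual gerbe. This is a gerbe of finite type over a finitely generated extension $k(\xi)$ of $k$, and every morphism from the spectrum of a field with image $\xi$ factors through it; see \cite[Thm.~11.3]{LM} and \cite[Thm.~B.2]{Ry}.

A vector bundle $E$ on $X_\Omega$, for a field $\Omega\supset k$, thus determines an embedding $k(\xi)\to\Omega$ which depends only on the isomorphism class of $E$. Its image is the \emph{field of moduli} $k(E)$. For a bundle over a domain we pass to the fraction field.

\begin{prop}\label{Moduli}
The field $k(E)$ does not change when $\Omega$ is enlarged. Moreover:
\begin{enumerate}
\item If $E$ is defined over a subfield $\Omega_0\supset k$, then $k(E)\subset\Omega_0$.
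\item If the base changes of $E$ along two $k$-embeddings $\Omega\to\Omega'$ are isomorphic, then the embeddings agree on $k(E)$.
\item If $\Omega$ is algebraically closed, $E$ is defined over a finite extension of $k(E)$.
\item A $k$-morphism from an open substack containing $E$ to a scheme sends $E$ to a point which is rational over $k(E)$.
\end{enumerate}
\end{prop}

\begin{proof}
The first assertion, (a) and (b) express that the embedding of $k(\xi)$ is functorial. For (c), the gerbe has a point over a finite extension of $k(\xi)$, and any two of its objects over an algebraically closed extension of $k(\xi)$ are isomorphic. For (d), a morphism from the gerbe to a scheme factors through $\Spec k(\xi)$.
\end{proof}

In Section~\ref{SectMain} we also used two standard facts. The Krull--Schmidt theorem holds for vector bundles on $X_\Omega$, since their endomorphism algebras are finite-dimensional. And if $\Omega$ is infinite, two bundles which become isomorphic over an extension are already isomorphic, since the isomorphisms form a Zariski open subset of the vector space of homomorphisms.

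\begin{thebibliography}{LRS}\small

\bibitem[An]{An} G.~Anderson, \emph{$t$-motives}, Duke Math.\ J.\ 53 (1986), 457--502.

\bibitem[And]{And} Y.~Andr\'e, \emph{$G$-functions and geometry}, Vieweg, 1989.

\bibitem[BH]{BH} G.~B\"ockle, U.~Hartl, \emph{Uniformizable families of $t$-motives}, Trans.\ Amer.\ Math.\ Soc.\ 359 (2007), 3933--3972; arXiv:math/0411262.

\bibitem[Bo]{Bo} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ.\ Math.\ IH\'ES 93 (2001), 161--221.

\bibitem[Dw]{Dw} B.~Dwork, \emph{On the rationality of the zeta function of an algebraic variety}, Amer.\ J.\ Math.\ 82 (1960), 631--648.

\bibitem[EK]{EK} H.~Esnault, M.~Kerz, \emph{\'Etale cohomology of rank one $\ell$-adic local systems in positive characteristic}, arXiv:1908.08291.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Semistable vector bundles on Mumford curves}, Invent.\ Math.\ 74 (1983), 199--212.

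\bibitem[Gi]{Gi} D.~Gieseker, \emph{Stable vector bundles and the Frobenius morphism}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 6 (1973), 95--101.

\bibitem[Ha]{Ha} U.~Hartl, \emph{Uniformizing the stacks of abelian sheaves}, in: Number fields and function fields -- two parallel worlds, Progr.\ Math.\ 239, Birkh\"auser, 2005.

\bibitem[HJ]{HJ} U.~Hartl, A.-K.~Juschka, \emph{Pink's theory of Hodge structures and the Hodge conjecture over function fields}, arXiv:1607.01412.

\bibitem[JP]{JP} A.~J.~de Jong, M.~van der Put, \emph{\'Etale cohomology of rigid analytic spaces}, Doc.\ Math.\ 1 (1996), 1--56.

\bibitem[K\"o]{Ko} U.~K\"opf, \emph{\"Uber eigentliche Familien algebraischer Variet\"aten \"uber affinoiden R\"aumen}, Schriftenreihe Math.\ Inst.\ Univ.\ M\"unster (2) 7, 1974.

\bibitem[La]{La} Y.~Laszlo, \emph{A non-trivial family of bundles fixed by the square of Frobenius}, C.~R.\ Acad.\ Sci.\ Paris 333 (2001), 651--656.

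\bibitem[LM]{LM} G.~Laumon, L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[LRS]{LRS} G.~Laumon, M.~Rapoport, U.~Stuhler, \emph{$\mathcal D$-elliptic sheaves and the Langlands correspondence}, Invent.\ Math.\ 113 (1993), 217--338.

\bibitem[LS]{LS} H.~Lange, U.~Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math.\ Z.\ 156 (1977), 73--83.

\bibitem[LZ]{LZ} R.~Liu, X.~Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent.\ Math.\ 207 (2017), 291--343.

\bibitem[Pe]{Pe} A.~Petrov, \emph{Geometrically irreducible $p$-adic local systems are de Rham up to a twist}, arXiv:2012.13372.

\bibitem[Ry]{Ry} D.~Rydh, \emph{\'Etale d\'evissage, descent and pushouts of stacks}, J.\ Algebra 331 (2011), 194--223.

\bibitem[Si]{Si} C.~Simpson, \emph{Subspaces of moduli spaces of rank one local systems}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 26 (1993), 361--401.

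\bibitem[St]{St} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Ya]{Ya} Y.~Yang, \emph{The fixed point locus of the Verschiebung on $M_X(2,0)$ for genus-2 curves $X$ in characteristic 2}, arXiv:1111.5887.

\end{thebibliography}

\end{document}
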